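\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The optimal number of unipotent factors]{The Optimal Number of Unipotent Factors of a Vector Bundle Automorphism}
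\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a nullhomotopic special automorphism of a complex vector bundle of rank $k\geq2$ over a CW-complex of dimension $d$ is a product of $\lfloor d/(2k-2)\rfloor+3$ unipotent automorphisms. The same holds holomorphically over a Stein space of complex dimension $d$, which solves a problem of Hultgren and Wold in every rank. In both settings the number is optimal for all $d$ and $k$.
\end{abstract}

\maketitle

\section{Introduction}

Every matrix in $\SL_k(\C)$ is a product of three unipotent matrices \cite{FS86}. If the matrix depends on a parameter, more factors are needed and their number is hard to control. Vaserstein \cite{Vas88}, extending joint work with Thurston \cite{TV86}, factored nullhomotopic maps from a $d$-dimensional normal space to $\SL_k(\C)$ into unitriangular ones. His bound on the number of factors depends only on $d$ and $k$, but it is not explicit. Six factors suffice when $k$ is very large compared to $d$ \cite{DV88}, and work of Phillips \cite{Phi94} gives a lower bound of order $d/k^2$. See the survey \cite{HK25} for these and related results.

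Let now $V\to X$ be a complex vector bundle of rank $k$. An automorphism $S$ of $V$ is \emph{special} if it has determinant one on every fiber, and \emph{unipotent} if $S-\id$ is nilpotent on every fiber. It is \emph{nullhomotopic} if it can be joined to the identity by a homotopy of continuous special automorphisms. Products of unipotent automorphisms are nullhomotopic. Hultgren and Wold \cite{HW} proved the converse over locally finite, finite dimensional CW-complexes, and asked how many factors are needed. Our first two results give the exact answer.

\begin{theorem}\label{thm:1}
Let $X$ be a CW-complex of dimension at most $d$, let $V\to X$ be a complex vector bundle of rank $k\geq2$, and let $S$ be a nullhomotopic special automorphism of $V$. Then there are unipotent automorphisms $E_1,\ldots,E_N$ of $V$ with
$$S=E_1\circ\cdots\circ E_N,\qquad N=\Big\lfloor\frac{d}{2k-2}\Big\rfloor+3.$$
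\end{theorem}

\begin{theorem}\label{thm:2}
For all $d\geq0$ and $k\geq2$ there are a finite CW-complex $X$ of dimension at most $d$, a complex vector bundle $V\to X$ of rank $k$, and a nullhomotopic special automorphism $S$ of $V$ which is not a product of $\lfloor d/(2k-2)\rfloor+2$ continuous unipotent automorphisms. There is also such an example in which $X$ is a Stein manifold of complex dimension $d$ and $V$ and $S$ are holomorphic.
\end{theorem}

\begin{remark}
Optimality refers to the class of all bundles of rank $k$. We do not determine the best number for trivial bundles, or for unitriangular factors. Our method does not apply to real vector bundles, which are also treated in \cite{HW}.
\end{remark}

\subsection{Gromov's Vaserstein problem for vector bundles}
Ivarsson and Kutzschebauch \cite{IK12} proved the holomorphic version of Vaserstein's theorem, answering a question of Gromov \cite{Gro89}. The corresponding problem for holomorphic vector bundles was posed in \cite{HW}. Ioni\c t\u a and Kutzschebauch \cite{IoK} solved it in rank two, without an explicit number of factors. To our knowledge it has remained open in higher rank.

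\begin{theorem}\label{thm:3}
Let $X$ be a reduced Stein space of complex dimension at most $d$, let $V\to X$ be a holomorphic vector bundle of rank $k\geq2$, and let $S$ be a nullhomotopic special holomorphic automorphism of $V$. Then $S$ is a product of $\lfloor d/(2k-2)\rfloor+3$ unipotent holomorphic automorphisms.
\end{theorem}

This number is optimal by Theorem~\ref{thm:2}. A unipotent automorphism has a polynomial logarithm, so Theorems~\ref{thm:1} and~\ref{thm:3} also write $S$ as a product of equally many exponentials (compare \cite{DK19}).

\subsection{Elementary factors}
The factors in \cite{HW} are \emph{elementary}: $E_j-\id$ has rank at most one and square zero. We can also prescribe a bound on the rank.

\begin{theorem}\label{thm:4}
Let $X,V,S$ be as in Theorem~\ref{thm:1}, or as in Theorem~\ref{thm:3} with $d\geq2$. Let $1\leq\rho\leq k-1$ and assume that
$$\rho N\geq\lfloor d/2\rfloor+2k-1.$$
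Then $S$ is a product of $N$ continuous (resp.\ holomorphic) unipotent automorphisms $E_j$ with $\operatorname{rank}(E_j-\id)\leq\rho$ everywhere. In particular, $\lfloor d/2\rfloor+2k-1$ elementary factors suffice.
\end{theorem}

We make no claim of optimality for $\rho<k-1$.

\subsection{Overview of proofs}
A factorization $g=u_1\cdots u_N$ is the monodromy of a logarithmic connection on a bundle over $\PP^1$, with nilpotent residues at $N$ points and a logarithm of $g$ as residue at infinity. Fix the bundle, and flags which the residues must respect. Then finding the connection is a \emph{linear} problem, and it is solvable when the bundle with its flags has only scalar endomorphisms. This fails in codimension at least $\rho N-2(k-1)$. General position then gives the continuous result. The same linear structure provides the sprays needed for an Oka principle.

Several of these ideas have a history. The criterion for the existence of a connection goes back to Weil and Atiyah \cite{Ati57}. Its use for factoring a single matrix is familiar from the Deligne--Simpson problem \cite{CB04,Soi}. Our codimension estimate is a variant, for degenerating flags, of the ``very good'' property of Beilinson and Drinfeld \cite{BD}, studied for parabolic bundles by Soibelman \cite{Soi}; its proof follows ideas of Laumon \cite{Lau88}. The covering in Section~\ref{sec:cover} is a complexification of the standard covering of $\mathrm{SU}_k$ used in \cite{Mei03}. Passing from continuous to holomorphic factors by a stratified Oka principle is the strategy of \cite{IK12}. We use Kusakabe's form of that principle \cite{Kus21}.

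\subsection{Organisation of the paper}
Section~\ref{sec:conn} studies the product map by means of connections. It relies on the codimension estimate, Proposition~\ref{prop:codim}, which is proved in Section~\ref{sec:codim}. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{thm:1}--\ref{thm:4}.

\section{The product map and logarithmic connections}\label{sec:conn}

Fix $k\geq2$ and $1\leq\rho\leq k-1$, and put
$$G=\SL_k(\C),\qquad c_N=\rho N-2(k-1).$$
We only consider $N$ with $c_N\geq1$. The inequality in Theorem~\ref{thm:4} says that $d<2c_N$.

\subsection{A family of unipotent matrices}
A \emph{flag with $b$ blocks} is a chain $0=F_0\subsetneq\cdots\subsetneq F_b=\C^k$. It is \emph{trivial} if $b=1$. Its \emph{nilradical} consists of the endomorphisms mapping each $F_i$ into $F_{i-1}$. Under the trace form, the annihilator of the nilradical is the algebra of endomorphisms preserving the flag.

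Let $Z=(\C^k)^\rho\oplus\bigoplus_{i=1}^\rho\Lambda^{i+1}(\C^k)^*$. For $(v,\omega)\in Z$ define $\nu(v,\omega)\in\End\C^k$ by
$$\nu(v,\omega)x=\sum_{i=1}^\rho\omega_i(v_1,\ldots,v_i,x)\,v_i.$$
Let $p=p(v)\in\{0,\ldots,\rho\}$ be maximal such that $v_1,\ldots,v_p$ are independent. The spans of $v_1,\ldots,v_i$ for $i\leq p$ define a flag $F(v)$ with $p+1$ blocks. The terms with $i>p$ in the sum vanish. For $i\leq p$, the form $\omega_i(v_1,\ldots,v_i,\cdot)$ is an arbitrary linear form vanishing on $v_1,\ldots,v_i$. Hence $\omega\mapsto\nu(v,\omega)$ is a linear map \emph{onto} the nilradical of $F(v)$. In particular $\exp\nu(v,\omega)$ is unipotent and differs from the identity by a map of rank at most $\rho$.

The \emph{product map} is
$$\mu:Z^N\to G,\qquad \mu(y)=\exp\nu(v_1,\omega_1)\cdots\exp\nu(v_N,\omega_N).$$
From now on $(v_j,\omega_j)$ denotes the $j$-th component of $y\in Z^N$, and $v_j=(v_{j1},\ldots,v_{j\rho})$. The map $\mu$ is $\GL_k(\C)$-equivariant. It therefore makes sense on the vector bundle $Z(V)^N$ associated with $V$, and our task is to find a section $y$ of this bundle with $\mu(y)=S$.

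\subsection{The Riemann--Hilbert correspondence}
Fix distinct points $a_1,\ldots,a_N\in\C\setminus\{0\}$, and disjoint paths from a base point to $a_1,\ldots,a_N,\infty$. Order them so that monodromies along the corresponding loops satisfy $M_1\cdots M_NM_\infty=\id$. At each of these points fix a local coordinate $w$ and a branch of $\log w$ along the path. When $N$ is decreased, we keep the choices at the remaining points.

A \emph{logarithmic connection} on a holomorphic bundle over $\PP^1$ is a connection with at most simple poles at these points. We recall some classical facts (see \cite{Del70}). Suppose that no two eigenvalues of the residue $r$ at a pole differ by a nonzero integer. Then there is a unique local trivialization, extending the identity of the fiber, in which the connection is $d+r\,dw/w$. It depends holomorphically on parameters. The map $x\mapsto w^{-r}x$ identifies the fiber at the pole with the space of horizontal sections at the base point, and the monodromy is $\exp(-2\pi ir)$.

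By a \emph{logarithm} of $g\in G$ we mean a polynomial $R$ in $g$ with $\exp(2\pi iR)=g$. It amounts to a choice of one value of $(2\pi i)^{-1}\log\lambda$ for each eigenvalue $\lambda$. No two eigenvalues of $R$ differ by a nonzero integer, and $\tr R\in\mathbb Z$.

Let $y\in Z^N$ and let $R$ be a logarithm of $\mu(y)$. Glue the local system with monodromies $\exp\nu(v_j,\omega_j)$ and $\mu(y)^{-1}$ to the local models with residues
\begin{equation}\label{eq:res}
-\nu(v_j,\omega_j)/2\pi i\quad\text{at }a_j
\end{equation}
and $R$ at $\infty$. This gives a bundle $\cE(y,R)$ of degree $-\tr R$ with a logarithmic connection. Its fibers at the poles are identified with $\C^k$.

Conversely, suppose that we have a logarithmic connection, data $(v_j,\omega_j)$ in the fibers at the $a_j$ such that the residues are \eqref{eq:res}, and a frame at $\infty$ in which the residue $R$ is a logarithm of some $g$. Transporting the data to $\C^k$ by the identifications above gives $y\in Z^N$ with $\mu(y)=g$. The given objects are then uniquely isomorphic to those built from $(y,R)$. Both constructions are holomorphic in families.

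\begin{definition}
A bundle over $\PP^1$ with flags in the fibers at $a_1,\ldots,a_N,\infty$ is \emph{simple} if every endomorphism preserving the flags is scalar. A \emph{marking} $\fm=(R,F)$ of $g\in G$ consists of a logarithm $R$ and a flag $F$ whose members are sums of generalized eigenspaces of $g$. A point $y\in\mu^{-1}(g)$ is \emph{$\fm$-simple} if $\cE(y,R)$, with the flags $F(v_j)$ at $a_j$ and $F$ at $\infty$, is simple.
\end{definition}

The holomorphic functional calculus extends a marking of $g$ to all nearby matrices. A \emph{marking over an open set} $U\subset G$ is a family of markings which is locally of this form, with $\tr R$ and the number $b$ of blocks constant. We write $Y(\fm)$ or $Y_N(\fm)$ for the set of $\fm$-simple points in $\mu^{-1}(U)$. An endomorphism $\xi$ preserves $F(v_j)$ exactly when
\begin{equation}\label{eq:wedge}
v_{j1}\wedge\cdots\wedge v_{ji}\wedge\xi(a_j)v_{ji}=0,\qquad i=1,\ldots,\rho.
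\end{equation}
These equations are linear in $\xi$ and holomorphic in $y$. By semicontinuity, the complement of $Y(\fm)$ in $\mu^{-1}(U)$ is a closed analytic subset.

\subsection{Parameter spaces}\label{sec:param}
For $a\geq0$ let $P_a$ be the affine space of triples $(A,C,\tilde v)$, where $A$ is an $a\times a$-matrix, $C$ is a $k\times a$-matrix, and $\tilde v=(\tilde v_{ji})\in(\C^{a+k})^{\rho N}$. The locus where $C$ annihilates an eigenvector of $A$ is closed algebraic of codimension at least $k$. Let $P_a^\circ$ be its complement. A point of $P_a^\circ$ defines a bundle $\cF$ of rank $k$ and degree $a$ by
$$0\longrightarrow\cO(-[\infty])^a\xrightarrow{\ \binom{z-A}{-C}\ }\cO^{a+k}\longrightarrow\cF\longrightarrow0.$$
We have $H^0(\cF)=\C^{a+k}$ and $H^1(\cF(-[\infty]))=0$. The fiber at $\infty$ is $\C^{a+k}/\C^a=\C^k$, and $\tilde v_{ji}$ gives a vector $v_{ji}\in\cF_{a_j}$.

Conversely, let $\cF$ have rank $k$ and degree $a$ and satisfy $H^1(\cF(-[\infty]))=0$, so that it is a sum of line bundles of nonnegative degree. Let a frame at $\infty$ and vectors $v_{ji}\in\cF_{a_j}$ be given. Choose an \emph{adapted basis} of $H^0(\cF)$, meaning that its first $a$ members vanish at $\infty$ and its last $k$ members restrict to the frame. Choose also sections $\tilde v_{ji}$ with values $v_{ji}$ at $a_j$. Let $\binom AC$ be the matrix of multiplication by $z$ from $H^0(\cF(-[\infty]))$ to $H^0(\cF)$. The resulting point of $P_a^\circ$ gives back the data we started with, and this construction is inverse to the previous one.

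The following estimate is proved in Section~\ref{sec:codim}.

\begin{proposition}\label{prop:codim}
Let $F$ be a flag in $\C^k$ with $b$ blocks. The points of $P_a^\circ$ for which $\cF$, with the flags $F(v_j)$ at $a_j$ and $F$ at $\infty$, is not simple form a closed algebraic subset of codimension at least $c_N+b-1$.
\end{proposition}

We denote the complement of this subset in $P_a^\circ$ by $P_a^s$. The next proposition is the linearization on which the paper rests.

\begin{proposition}\label{prop:lin}
Let $\fm=(R,F)$ be a marking over a sufficiently small neighbourhood $U$ of $g_0\in G$, and define $P_a^s$ using $F(g_0)$. For every large integer $\ell$, with $a=k\ell-\tr R$, there are a holomorphic affine bundle $\cA_\ell\to U\times P_a^s$ and a holomorphic submersion $\Psi_\ell:\cA_\ell\to Y(\fm)$ over $U$ with the following properties.
\begin{itemize}
\item[(1)] For $\alpha\in\cA_\ell$, the bundle $\cE(\Psi_\ell(\alpha),R)$ with its flags is isomorphic to $\cF(-\ell[0])$ with its flags, where $\cF$ is given by the image of $\alpha$ in $P_a^s$.
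\item[(2)] Every continuous map from a cube to $Y(\fm)$ lifts to $\cA_\ell$ for large $\ell$. Every holomorphic map to $Y(\fm)$ defined near a compact convex set lifts holomorphically near that set for large $\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
The flag $F(g)$ comes from a decomposition of $\C^k$ into $g$-invariant summands with disjoint spectra. Choose a holomorphic map $h:U\to\GL_k(\C)$ such that $h(g)$ carries the decomposition at $g_0$ to the one at $g$. Put $\tilde R(g)=h(g)^{-1}R(g)h(g)$, and let $\fu$ be the nilradical of $F(g_0)$. Since $\tilde R(g)$ is block diagonal and $\operatorname{ad}\tilde R(g)$ is invertible on $\fu$, the group $\exp\fu$ acts simply transitively on $\tilde R(g)+\fu$ by conjugation.

For $p\in P_a^s$ put $\cE=\cF(-\ell[0])$. This bundle has degree $-\tr R$ and the same fibers as $\cF$ at the poles. Let the fiber of $\cA_\ell$ over $(g,p)$ consist of all $(\nabla,\omega_1,\ldots,\omega_N)$, where $\omega_j\in\bigoplus_i\Lambda^{i+1}\cE_{a_j}^*$ and $\nabla$ is a logarithmic connection on $\cE$ with residues \eqref{eq:res} and with residue $\tilde R(g)+u$ at $\infty$ for some $u\in\fu$.

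We claim that this affine space is nonempty and of constant dimension. A connection with prescribed residues $r_x$ differs from a fixed meromorphic connection by an $\End\cE$-valued one-form with prescribed principal parts. By Serre duality it exists if and only if
\begin{equation}\label{eq:weil}
\sum_x\tr(\xi(x)r_x)=\tau(\xi)\quad\text{for all }\xi\in H^0(\End\cE).
\end{equation}
Here $\tau$ is a linear form depending only on $\cE$, and $\tau(\id)=-\deg\cE$. The unknowns $(\omega,u)$ contribute to the left side of \eqref{eq:weil} a linear form in $\xi$ which depends linearly on $(\omega,u)$. The common kernel of these forms consists of the $\xi$ preserving all flags, that is, of the scalars. So every linear form vanishing at $\id$ occurs. For $\xi=\id$, equation \eqref{eq:weil} reads $\tr R=-\deg\cE$, which holds. Thus \eqref{eq:weil} is solvable, and it imposes $h^0(\End\cE)-1$ independent conditions on $(\omega,u)$. Given the residues, $\nabla$ is determined up to a space of dimension $h^1(\End\cE)$. As $h^0(\End\cE)-h^1(\End\cE)=k^2$, the claim follows.

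Locally in $p$, the connections with simple poles at the $a_j$ and a pole of fixed large order at $\infty$ form a holomorphic affine bundle. Our conditions are affine equations on these connections and on $\omega$. They are holomorphic in $(g,p)$, solvable, and of constant rank. Hence $\cA_\ell$ is a holomorphic affine bundle.

Given a point of $\cA_\ell$, change the frame at $\infty$ first by the element of $\exp\fu$ which turns the residue into $\tilde R(g)$, and then by $h(g)$. The residue becomes $R(g)$ and the flag becomes $F(g)$. The Riemann--Hilbert correspondence gives a point of $Y(\fm)$ over $g$. This defines $\Psi_\ell$, and (1) holds.

By Section~\ref{sec:param}, a point of $\Psi_\ell^{-1}(y)$ amounts to three successive choices: an element of $\exp\fu$, an adapted basis of $H^0(\cE(y,R)(\ell[0]))$, and sections $\tilde v_{ji}$. They can be made exactly when $H^1(\cE(y,R)(\ell[0]-[\infty]))=0$. This condition defines open subsets of $Y(\fm)$ which increase with $\ell$ and exhaust it. Over these subsets, the spaces of sections form holomorphic vector bundles by Grauert's base change theorem. So $\Psi_\ell$ is a composition of three holomorphic principal or affine bundles over its image. Such bundles are trivial over cubes, and holomorphically trivial over convex domains. This gives (2).
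\end{proof}

\subsection{Lifting properties}
Following \cite{Kus21}, a holomorphic submersion $\pi:Y\to B$ is \emph{convexly elliptic} if $B$ is covered by open sets $B'$ with the following property. Let $f$ be a holomorphic map into $\pi^{-1}(B')$, defined near a compact convex set $K\subset\C^n$. Then there are a neighbourhood $\Omega$ of $K$ and a holomorphic map $s:\Omega\times\C^M\to Y$ such that $s(x,0)=f(x)$, $\pi(s(x,t))=\pi(f(x))$, and each $s(x,\cdot)$ is a submersion at $0$ into the fiber. Such a map $s$ is a \emph{dominating spray} over $f$. The property is local on the base and is preserved by pull-back.

\begin{lemma}\label{lem:fib}
Let $\fm$ be a marking over $U$. Then $\mu:Y(\fm)\to U$ is a surjective submersion and a Serre fibration. If $c_N\geq2$, it is convexly elliptic.
\end{lemma}

\begin{proof}
All assertions are local on $U$, so Proposition~\ref{prop:lin} applies. Since $P_a^s\neq\emptyset$, the map $\cA_\ell\to U$ is a surjective submersion and a Serre fibration. By property (2), the same holds for $Y(\fm)\to U$.

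If $c_N\geq2$, then $P_a^s$ is the complement of an algebraic set of codimension at least two in an affine space. It therefore admits a dominating spray $s_0:P_a^s\times\C^M\to P_a^s$ over its identity map (see \cite[0.5.B]{Gro89} or \cite[Section 5.6]{For17}). Lift the given map $f$ to $\cA_\ell$ over a convex domain $\Omega\supset K$, and let $p:\Omega\to P_a^s$ be the projection of the lift. Pull $\cA_\ell$ back to $\Omega\times\C^M$ by $(x,t)\mapsto(\mu(f(x)),s_0(p(x),t))$. The resulting affine bundle has a holomorphic trivialization in which the lift is the zero section over $\Omega\times\{0\}$. Its total space thus gives a dominating spray over the lift. Compose it with the submersion $\Psi_\ell$.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $\fm=(R,F)$ be a marking over $U$, and let $\fm_0$ consist of $R$ and the trivial flag. Let $Q$ be a cube of dimension less than $2c_N$, let $T,Q_0\subset Q$ be closed, and let $f:Q\to Z^N$ be continuous with $f(T)\subset Y(\fm)$ and $f(T\cap Q_0)\subset Y(\fm_0)$. Then $f$ is a uniform limit of maps $f'$ with $\mu\circ f'=\mu\circ f$, with $f'=f$ on $Q_0$, and with $f'(T)\subset Y(\fm_0)$.
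\end{lemma}

\begin{proof}
The set of $x\in T$ with $f(x)\notin Y(\fm_0)$ is compact and disjoint from $Q_0$. Cover it by the interiors of finitely many small cubes. Choose each one inside a slightly larger cube which misses $Q_0$ and on which $f$ lifts to some $\cA_\ell$. By Proposition~\ref{prop:codim}, the points of $P_a^s$ which are not simple for the trivial flag at $\infty$ form an algebraic set of real codimension at least $2c_N$. A small perturbation of the $P_a^s$-component, supported in the larger cube, avoids this set on the smaller cube. Lift the perturbation to $\cA_\ell$, keeping the $U$-component, and apply $\Psi_\ell$. Treat the cubes one after another. Since $Y(\fm_0)$ is open, sufficiently small perturbations preserve what has already been achieved.
\end{proof}

For $N\leq N'$ let $Y_{N,N'}(\fm)=Y_N(\fm)\times(\C^k)^{\rho(N'-N)}$. We embed this set in $Z^{N'}$ by putting $\omega_j=0$ for $j>N$. The additional factors are then the identity, the bundle $\cE$ is unchanged, and the additional flags can only reduce the number of endomorphisms. Thus $Y_{N,N'}(\fm)\subset Y_{N'}(\fm)$, and both are Serre fibrations over $U$.

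\begin{lemma}\label{lem:pair}
If the flag of $\fm$ has $b$ blocks, the fibers of $(Y_{N'}(\fm),Y_{N,N'}(\fm))$ are $(2c_N+2b-3)$-connected pairs.
\end{lemma}

\begin{proof}
Use Proposition~\ref{prop:lin} for $N'$, over a fixed $g\in U$. Let $P'\subset P_a^s$ be the open set of points which remain simple when the flags at $a_j$, $j>N$, are ignored. Its complement has codimension at least $c_N+b-1$. The preimage of $Y_{N,N'}(\fm)$ under $\Psi_\ell$ is the affine subbundle $\cA'$ of $\cA_\ell|_{P'}$ given by $\omega_j=0$ for $j>N$.

Consider a cube of dimension at most $2c_N+2b-3$ in the larger fiber, with boundary in the smaller one, and lift it to $\cA_\ell$. By general position we can deform it, relative to its boundary, so that it lies over $P'$. Finally, $\cA'$ is a strong deformation retract of $\cA_\ell|_{P'}$. Apply $\Psi_\ell$ to these deformations.
\end{proof}

\subsection{A covering of $\SL_k(\C)$}\label{sec:cover}
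Let $\sigma(R)$ be the maximum of $\re(\alpha-\beta)$ over the eigenvalues $\alpha,\beta$ of $R$.

\begin{lemma}\label{lem:logs}
Let $R,R'$ be logarithms of $g$ with $\sigma(R),\sigma(R')<1$ and $\tr R'-\tr R=e\in\{0,\ldots,k-1\}$. Then $\Pi=R'-R$ is a spectral projection of rank $e$. The eigenvalues of $R$ on its image have smaller real parts than those on its kernel.
\end{lemma}

\begin{proof}
Write the eigenvalues of $R$ and $R'$ as $\alpha_i$ and $\alpha_i+n_i$, $i=1,\ldots,k$. The map $\Pi$ acts on the generalized eigenspaces by the integers $n_i$. The assumption on $\sigma$ gives $n_i-n_j<2$. As $\sum n_i=e$, every $n_i$ is $0$ or $1$. If $n_i=1$ and $n_j=0$, then $\re(\alpha_i+1-\alpha_j)<1$.
\end{proof}

For $m=0,\ldots,k-1$ let $U_m\subset G$ be the open set of matrices having a logarithm $R_m$ with $\tr R_m=m$ and $\sigma(R_m)<1$. This logarithm is unique by Lemma~\ref{lem:logs}. Put $\theta=1-1/(2k)$ and
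$$U_m'=\{g\in U_m:\sigma(R_m)<\theta\},\qquad C_m=\{g\in U_m:\sigma(R_m)\leq\theta\}.$$
These sets are invariant under conjugation, and $C_m$ is closed in $G$. The open sets $U_m'$ cover $G$. Indeed, the arguments of $k$ eigenvalues leave a gap of at least $2\pi/k$ on the circle. This gives a logarithm with $\sigma\leq1-1/k$, and adding an integer brings its trace into $\{0,\ldots,k-1\}$.

For nonempty $I\subset\{0,\ldots,k-1\}$ put $U_I=\bigcap_{m\in I}U_m$, and pick $m\in I$. By Lemma~\ref{lem:logs}, for each $m'\in I\setminus\{m\}$ we have $R_{m'}=R_m+\Pi_{m'}$ on $U_I$, up to an integer scalar. The kernels of the projections $\Pi_{m'}$ are nested, proper, nonzero and distinct. They form a flag with $|I|$ blocks, which together with $R_m$ is a marking over $U_I$. Denote the corresponding set of simple points by $Y^I$ or $Y^I_N$, and write $Y^m=Y^{\{m\}}$. These sets are $\GL_k(\C)$-invariant.

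\begin{lemma}\label{lem:mono}
The set $Y^I$ does not depend on the choice of $m\in I$. If $\emptyset\neq J\subset I$, then $Y^J\cap\mu^{-1}(U_I)\subset Y^I$.
\end{lemma}

\begin{proof}
The bundles $\cE(y,R_{m'})$, $m'\in I$, agree over $\C$, together with their flags at the $a_j$. Near $\infty$, an endomorphism $\xi$ of $\cE(y,R_m)$ is represented in the trivialization of $\cE(y,R_{m'})$ by $w^{-\Pi_{m'}}\xi w^{\Pi_{m'}}$. This is holomorphic if and only if $\xi(\infty)$ preserves $\ker\Pi_{m'}$. So $y\in Y^I$ means the following: an endomorphism over $\C$ which preserves the flags $F(v_j)$ and extends to all the bundles $\cE(y,R_{m'})$, $m'\in I$, is scalar. Both claims follow.
\end{proof}

\section{Bundles with non-scalar endomorphisms}\label{sec:codim}

This section proves Proposition~\ref{prop:codim}. We begin with an elementary inequality.

\begin{lemma}\label{lem:ineq}
Let $r,q\geq1$ with $r+q=k$. Let $r=\sum_{i=1}^nr_i$ and $q=\sum_{i=1}^nq_i$, where $r_i,q_i$ are nonnegative integers with $r_i+q_i\geq1$. Then
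$$rq-\sum_ir_iq_i\geq(n-1)\frac{rq}{k-1}.$$
\end{lemma}

\begin{proof}
The function $xy/(x+y-1)$ is nondecreasing in each variable for $x,y\geq1$. Hence $r_iq_i\leq(r_i+q_i-1)rq/(k-1)$, and this also holds if $r_iq_i=0$. Now sum over $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:codim}]
The non-simple locus is closed algebraic by \eqref{eq:wedge} and semicontinuity. Fix $p_1,\ldots,p_N$, and let $P\subset P_a^\circ$ be the stratum where $p(v_j)=p_j$ for all $j$. It is smooth of codimension
$$\sum_{p_j<\rho}(k-p_j)\geq\rho N-\sum_jp_j.$$
Put $B=\sum_jp_j+b-1$. It suffices to show that each irreducible component $\Sigma$ of the non-simple locus of $P$ has codimension at least $B-2(k-1)$ in $P$. We may assume that $B\geq2(k-1)$.

At a point of $P$, let $\cH\subset\End\cF$ be the sheaf of endomorphisms preserving the flags. The Kodaira--Spencer map $\kappa:TP\to H^1(\cH)$ is surjective. Indeed, each class is tangent to a deformation of $\cF$ with its flags. The vanishing of $H^1(\cF(-[\infty]))$ persists along the deformation. So the frame, the vectors and the choices of Section~\ref{sec:param} extend, and they give a curve in $P$.

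At a point of $\Sigma$, the finite dimensional algebra $H^0(\cH)$ contains a non-scalar element. A suitable polynomial in it is a non-scalar $\xi$ with $\xi^2=\varepsilon\xi$, where $\varepsilon\in\{0,1\}$. The pairs consisting of a point and such a $\xi$ form an algebraic family mapping onto $\Sigma$. By generic smoothness and generic flatness, we can choose $\xi$ holomorphically on a small open subset of the smooth part of $\Sigma$, with $\varepsilon$ fixed. We can also arrange that the kernels $K=\ker\xi$ form a family of subbundles in constant position relative to all flags. Put $Q=\cF/K$, and let $r,q\geq1$ be the ranks of $K$ and $Q$. Note that $\xi$ induces the scalar $\varepsilon$ on $Q$.

Let $\cH_K\subset\cH$ be the subsheaf preserving $K$. Let $\cN\subset\cH_K$ be the subsheaf of endomorphisms which vanish on $K$ and take values in $K$. The formula $\beta(h)=[h,\xi]$ defines a sheaf map $\beta:\cH_K\to\cN$.

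This map is generically surjective. If $\varepsilon=1$, it is the identity on $\cN$. If $\varepsilon=0$, then $\xi$ induces a generically injective map $Q\to K$. At a general point of $\PP^1$, any map $Q\to K$ is therefore of the form $h\xi=[h,\xi]$ for some $h$ with values in $K$. Since $\PP^1$ is a curve, $\beta_*:H^1(\cH_K)\to H^1(\cN)$ is surjective.

Consider a curve in our open subset of $\Sigma$. Choose local trivializations over $\PP^1$, holomorphic along the curve, in which $K$ and the flags are constant. Differentiating the transition maps gives a cocycle $\eta=(\eta_{st})$ in $\cH_K$. Its image in $H^1(\cH)$ is the Kodaira--Spencer class of the curve. The derivatives $\dot\xi_s$ of the local expressions for $\xi$ are sections of $\cN$, and $\dot\xi_s-\dot\xi_t=[\eta_{st},\xi]$. Hence $\beta_*[\eta]=0$, and so
$$\dim\kappa(T\Sigma)\leq h^1(\cH_K)-h^1(\cN).$$
Using the surjectivity of $\kappa$ and the inequality $h^0(\cH)\geq h^0(\cH_K)$, we obtain
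\begin{equation}\label{eq:codim}
\operatorname{codim}_P\Sigma\geq h^1(\cH)-h^1(\cH_K)+h^1(\cN)\geq-\chi(\cH/\cH_K)-\chi(\cN).
\end{equation}

At each of the points $a_1,\ldots,a_N,\infty$, choose a basis adapted to both $K$ and the flag. This identifies $\cH/\cH_K$ and $\cN$ with the subsheaves of $\Hom(K,Q)$ and $\Hom(Q,K)$ preserving the induced filtrations. Suppose that the $i$-th block of the flag contributes $r_i$ dimensions to $K$ and $q_i$ dimensions to $Q$. Then the colengths of the two subsheaves at that point add up to $\sum_{i\neq i'}r_iq_{i'}=rq-\sum_ir_iq_i$. Moreover, $\chi(\Hom(K,Q))+\chi(\Hom(Q,K))=2rq$. The flags have $p_1+1,\ldots,p_N+1$ and $b$ blocks. By Lemma~\ref{lem:ineq}, the right side of \eqref{eq:codim} is therefore at least
$$\frac{rq}{k-1}\big(B-2(k-1)\big)\geq B-2(k-1),$$
since $rq\geq k-1$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

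We use two open, $\GL_k(\C)$-invariant subsets of $Z^N$:
\begin{align*}
Y^*&=\{y:y\in Y^m\text{ for every $m$ with }\mu(y)\in C_m\},\\
Y&=\{y:y\text{ is $\fm$-simple for some marking $\fm$ of }\mu(y)\}.
\end{align*}
The set $Y$ contains $Y^*$ and all $Y^I$. By Lemma~\ref{lem:fib}, $\mu:Y\to G$ is a submersion. Invariance allows us to speak of sections of $Z(V)^N$ with values in any of these sets.

\subsection{Continuous factorization over CW-complexes}

\begin{proposition}\label{prop:cw}
Let $X,V,S$ be as in Theorem~\ref{thm:1}, and assume that $d<2c_N$. Then $Z(V)^N$ has a continuous section $y$ with values in $Y^*$ such that $\mu(y)=S$.
\end{proposition}

\begin{proof}
We first prove a local statement. Let $j<2c_N$, let $h:[0,1]^j\times[0,1]\to G$ be continuous, and let a lift of $h$ to $Y^*$ be given on $[0,1]^j\times\{0\}$. We claim that it extends to a lift to $Y^*$ on the whole cube if $j+1<2c_N$, and on the boundary of the cube in any case.

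Subdivide the cube into prisms $D\times[t,t']$, where $D$ is a face of a fine cubical grid, so that $h$ maps each prism into some $U'_m$. Treat the prisms in order of increasing $t$, and for fixed $t$ in order of increasing dimension. On $D\times\{t\}\cup\partial D\times[t,t']$ we already have a lift to $Y^*$, and it takes values in $Y^m$. By Lemma~\ref{lem:fib} it extends to a lift $f$ to $Y^m$ on the prism.

Let $Q$ be the prism if $\dim D+1<2c_N$. Otherwise $\dim D=j=2c_N-1$; we then let $Q=D\times\{t'\}$ and discard the interior of the prism. For $m'\neq m$ put $T=Q\cap h^{-1}(C_{m'})$. By Lemma~\ref{lem:mono} we have $f(T)\subset Y^{\{m,m'\}}$, and this set can be defined using the logarithm $R_{m'}$. Lemma~\ref{lem:perturb} gives a small perturbation of $f$ on $Q$, fixed where the lift was already given, with $f(T)\subset Y^{m'}$. Doing this successively for all $m'\neq m$ gives a lift to $Y^*$ on $Q$. The claim follows.

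Now let $S_t$ be a homotopy from $\id$ to $S$. The identity matrix lies in $C_m$ only for $m=0$, and $R_0(\id)=0$. If all $\omega_j$ vanish, then $\cE(y,0)$ is the trivial bundle with the obvious identification of its fibers. By Proposition~\ref{prop:codim} with $a=0$, the $v$ for which $(v,0)\in Y^*$ form the complement in $(\C^k)^{\rho N}$ of an algebraic set of codimension at least $c_N$. This complement is $(2c_N-2)$-connected. As $d\leq2c_N-1$, the associated bundle over $X$ has a section. This is a lift of $S_0$ to $Y^*$.

We extend it by induction over the skeleta of $X$. The pull-back of $V$ by the characteristic map of a $j$-cell is trivial. Moreover, the pair $(D^j\times[0,1],\,D^j\times\{0\}\cup\partial D^j\times[0,1])$ is homeomorphic to $([0,1]^{j+1},[0,1]^j\times\{0\})$. So the claim gives a lift of the whole homotopy over the cells of dimension less than $d$, and a lift of $S_1$ over the cells of dimension $d$.
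\end{proof}

\subsection{Continuous factorization over Stein spaces}
A Stein space of complex dimension $d$ can have real dimension $2d$, so Proposition~\ref{prop:cw} alone would give about twice as many factors as we want. We remove the surplus using Hamm's theorem \cite{Ham83}: a Stein space of dimension at most $d$ has the homotopy type of a CW-complex of dimension at most $d$.

\begin{proposition}\label{prop:stein}
Let $X,V,S$ be as in Theorem~\ref{thm:3}, and assume that $d<2c_N$. Then $Z(V)^N$ has a continuous section $y$ with values in $Y$ such that $\mu(y)=S$.
\end{proposition}

\begin{proof}
Put $W_m=\{x\in X:S(x)\in U'_m\}$ and $W_I=\bigcap_{m\in I}W_m$. We first check that these open sets are Stein. Consider the convex domain
$$T_m=\Big\{\alpha\in\C^k:\sum\alpha_i=m,\ \re(\alpha_i-\alpha_j)<\theta\text{ for all }i,j\Big\}.$$
Its quotient by the symmetric group is Stein. By Lemma~\ref{lem:logs}, the elementary symmetric functions of the $e^{2\pi i\alpha_j}$ map this quotient injectively, hence biholomorphically, onto a domain in $\C^{k-1}$. The set $W_m$ is the preimage of this domain under the holomorphic map given by the coefficients of the characteristic polynomial of $S$. So $W_m$ and $W_I$ are Stein.

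The space $X$ and its open subsets are triangulable. Choose $N'\geq N$ with $2d<2c_{N'}$. Proposition~\ref{prop:cw} gives a lift $s$ of $S$ with $N'$ factors and with values in $Y^*$. Over $W_I$, the lifts of $S$ to $Y^I_{N'}$ and to $Y^I_{N,N'}$ are the sections of a pair of Serre fibrations $(\cY'_I,\cY_I)$. By Lemma~\ref{lem:mono}, both fibrations increase with $I$, and $s|_{W_I}$ is a section of $\cY_I'$.

Let $\Delta^I$ be the simplex with vertex set $I$. By induction on $|I|$ we construct families of sections
$$H_I:W_I\times\Delta^I\times[0,1]\to\cY'_I$$
which equal $s$ at time $0$, lie in $\cY_I$ at time $1$, and agree with $H_J$ on the faces $\Delta^J$, $J\subsetneq I$.

The values of $H_I$ are prescribed on $W_I\times D$, where $D=\Delta^I\times\{0\}\cup\partial\Delta^I\times[0,1]$ is a disc of dimension $|I|-1$. On $W_I\times\partial D$ they lie in $\cY_I$. To construct $H_I$, it suffices to deform this family of sections into $\cY_I$, relative to $W_I\times\partial D$. By Hamm's theorem, $(W_I\times D,W_I\times\partial D)$ is homotopy equivalent to a CW-pair of dimension at most $d+|I|-1$. By Lemma~\ref{lem:pair}, the pair of fibers is $(2c_N+2|I|-3)$-connected. Since
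$$d+|I|-1\leq2c_N+|I|-2\leq2c_N+2|I|-3,$$
obstruction theory provides the deformation.

Let $\tau=(\tau_m)$ be a partition of unity with $\operatorname{supp}\tau_m\subset W_m$. Consider $H_I(x,\tau(x),1)$, where $I$ is any set such that $x\in W_I$ and $\tau(x)\in\Delta^I$. This is independent of $I$ and continuous in $x$. Its first $N$ components form the required section.
\end{proof}

\subsection{Holomorphic factorization}
We use two results of Kusakabe \cite{Kus21}.
\begin{itemize}
\item[(K1)] \emph{Localization} (Theorem 1.3 and Corollary 5.13 there). A holomorphic submersion is convexly elliptic if its total space is covered by open sets with closed analytic complements, on each of which it is convexly elliptic.
\item[(K2)] \emph{The stratified Oka principle} (Section 3 there). Let $\cY\to X$ be a holomorphic submersion onto a reduced Stein space. Suppose that there are closed analytic sets $X=X_0\supset\cdots\supset X_n=\emptyset$ with smooth differences $X_i\setminus X_{i+1}$, over each of which $\cY$ is convexly elliptic. Then every continuous section is homotopic to a holomorphic one.
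\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:4}]
The assumption is that $d<2c_N$. A section $y$ with $\mu(y)=S$ gives the factors $E_j=\exp\nu(v_j,\omega_j)$. Thus the continuous case is Proposition~\ref{prop:cw}.

In the holomorphic case we have $c_N\geq2$, since $d\geq2$. Let $\cY\subset Z(V)^N$ consist of the points $y$ over $x\in X$ which belong to $Y$ and satisfy $\mu(y)=S(x)$. Locally over $X$, this is the pull-back of $\mu:Y\to G$ by $S$. So $\cY\to X$ is a holomorphic submersion, and it has a continuous section by Proposition~\ref{prop:stein}.

The sets where $S$ has at most a given number of distinct eigenvalues are analytic. We can therefore stratify $X$ as in (K2) so that this number is locally constant on each stratum. Let $B$ be a ball in a stratum, and trivialize $V$ over $B$. The distinct eigenvalues of $S$ are nowhere vanishing holomorphic functions on $B$. Hence every marking $\fm$ of any $S(x)$, $x\in B$, extends holomorphically over all of $B$.

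It follows that $\cY|_B$ is covered by the sets $\cY_\fm$ of $\fm$-simple points, where $\fm$ runs through these extensions. Each $\cY_\fm$ has closed analytic complement in $\cY|_B$. Locally over $B$ it is a pull-back of one of the submersions in Lemma~\ref{lem:fib}, so it is convexly elliptic. By (K1), $\cY|_B$ is convexly elliptic. By (K2), $\cY$ has a holomorphic section.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:3}]
For $\rho=k-1$, the condition $d<2c_N=2(N-2)(k-1)$ is equivalent to $N\geq\lfloor d/(2k-2)\rfloor+3$. So Theorem~\ref{thm:4} gives Theorem~\ref{thm:1}, and Theorem~\ref{thm:3} for $d\geq2$. If $d\leq1$ and $k\geq3$, we may replace $d$ by $2$ without changing $N$.

It remains to consider $d\leq1$ and $k=2$ in Theorem~\ref{thm:3}. Here $V$ is trivial, by Hamm's theorem and Grauert's Oka principle, and $\cO(X)$ has Bass stable rank one \cite{Bru19}. By \cite[Lemma 1]{VSS12}, $S=l_1u_1l_2u_2$ with $l_i$ lower and $u_i$ upper unitriangular. Then $S=l_1\,(u_1l_2u_1^{-1})\,(u_1u_2)$ is a product of three unipotent automorphisms.
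\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Put $m=\lfloor d/(2k-2)\rfloor$ and $n=m(k-1)$. In the topological case let $X=\C\PP^n$, with its tautological line bundle $L$. In the holomorphic case let $X$ be the product of $\C^{d-2n}$ with the affine manifold of rank one idempotents in $\End\C^{n+1}$, and let $L$ be the image of the idempotent. In both cases $H^*(X;\mathbb Z)=\mathbb Z[h]/(h^{n+1})$ with $h=c_1(L)$.

Let $V=L\oplus\C^{k-1}$ and $S=e^{2\pi i/k}\id$. A nullhomotopy is given by multiplication with $e^{-2\pi it(k-1)/k}$ on $L$ and with $e^{2\pi it/k}$ on $\C^{k-1}$.

Suppose that $S=E_1\cdots E_{m+2}$ with continuous unipotent $E_j$. Then $E_1,\ldots,E_{m+1}$ have no common invariant line in any fiber. Indeed, such a line would also be invariant under $E_{m+2}$. All the factors would act trivially on it, whereas $S$ does not. For $m=0$ this is already absurd, so assume that $m\geq1$.

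Let first $k\geq3$. Let $\lambda$ be the tautological line bundle over the projectivization $\PP(V)$, and put $t=c_1(\lambda^*)$. Then
$$H^*(\PP(V);\mathbb Z)=H^*(X;\mathbb Z)[t]/\big(t^{k-1}(t+h)\big).$$
Each $E_j$ defines a section of $\Hom(\lambda,V/\lambda)$ which vanishes at its invariant lines. The first $m+1$ of these sections have no common zero. So the Euler class
$$e=t^{k-1}+(k-1)t^{k-2}(t+h)$$
of this bundle satisfies $e^{m+1}=0$. The second summand of $e$ is annihilated by $t$, and both summands are divisible by $t$. Hence
$$e^{m+1}=t^{(m+1)(k-1)}=(-h)^nt^{k-1}\neq0,$$
a contradiction.

Let now $k=2$, so that $n=m$. The open sets $\{E_j\neq\id\}$, $j=1,\ldots,m$, cover $X$; otherwise an eigenline of $E_{m+1}$ would be a common invariant line. On the $j$-th set, $K=\ker(E_j-\id)$ is a line bundle and $E_j-\id$ induces an isomorphism $V/K\cong K$. Thus $h=2c_1(K)$ there. So $h$ vanishes modulo $2$ on each of $m$ open sets covering $X$, which forces $h^m=0$ modulo $2$. This is again a contradiction.
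\end{proof}

\end{document}
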